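\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theoremA}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CH}{\operatorname{CH}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

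\title{Chow motives of derived equivalent and of stably birational threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a complex Calabi--Yau threefold which is cut out, in a
rationally connected variety, by a section of a vector bundle. Suppose
that the sections of this bundle separate a general point from every
other point. For instance, $X$ may be any smooth complete intersection
of very ample divisors. We prove Orlov's conjecture for $X$: every
smooth projective variety derived equivalent to $X$ has the same
rational Chow motive as $X$. No finite-dimensionality is assumed, and
nothing is assumed about the equivalence. We also prove that, over any
field of characteristic zero, the rational Chow motive of a smooth
projective threefold is determined by its class in the Grothendieck
ring of varieties.
\end{abstract}

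\section*{Introduction}

All Chow groups and Chow motives are taken with coefficients in $\Q$.
Let $X$ and $Y$ be smooth projective complex varieties of dimension
$d$. An equivalence $\Db(X)\simeq\Db(Y)$ is represented by a complex on
$X\times Y$, and the Mukai vector of that complex is an invertible
correspondence. This correspondence has components in several
codimensions, whereas a morphism of motives $\h(X)\to\h(Y)$ is a cycle
of codimension exactly $d$. Orlov \cite{Orlov} conjectured that the
following holds nevertheless.\medskip

(O) If $\Db(X)\simeq\Db(Y)$, then $\h(X)\simeq\h(Y)$.\medskip

Orlov proved (O) when the kernel has support of dimension $d$. It was
proved for K3 surfaces by Huybrechts \cite{HuyK3}, and for surfaces in
general by Fu and Vial \cite{FV}. For threefolds, its consequence for
rational Hodge structures is a theorem of Achter, Casalaina-Martin and
Vial \cite{ACMV}. There are recent results on homological motives of
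hyper-K\"ahler and related varieties \cite{MSY,Abuaf}. To pass from
homological to rational equivalence, one usually has to assume that
homologically trivial correspondences are nilpotent, as in
\cite[\S3.3]{Abuaf}.

The difficulty is already present for Calabi--Yau threefolds. The Mukai
vector has a component of codimension two, and the Bloch--Beilinson
conjectures predict that it vanishes on the middle motives. This is not
known, and neither is the finite-dimensionality of the motive of a
general quintic threefold. Our main result needs neither statement.

\begin{theoremA}\label{mainA}
Let $X$ be a complex Calabi--Yau threefold which is a mobile zero locus
in the sense of Definition \ref{mobile}. Then every smooth projective
variety $Y$ with $\Db(Y)\simeq\Db(X)$ satisfies $\h(Y)\simeq\h(X)$.
This applies in particular when $X$ is
\begin{itemize}
\item a hypersurface in a rationally connected fourfold, whose linear
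system defines a map that is birational onto its image;
\item a complete intersection of very ample divisors in a rationally
connected variety;
\item a general anticanonical hypersurface in a maximal projective
crepant partial resolution of the toric fourfold of a reflexive
polytope, if the lattice points of the polytope generate the lattice.
\end{itemize}
\end{theoremA}

Birational Calabi--Yau threefolds are derived equivalent
\cite{Bridgeland}, so the conclusion also holds for every Calabi--Yau
threefold birational to such an $X$.

The closest earlier results are those of Laterveer
\cite{Lat1,Lat2,Lat3}. He proved that the motives agree for several
explicit derived equivalent pairs, among them the
Pfaffian--Grassmannian pair; see also \cite[Theorem 4.3]{roofs} for
pairs coming from roofs. Those proofs start from a geometric
correspondence between two given varieties. In Theorem \ref{mainA} the
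hypothesis bears on $X$ alone, and one does not need to know its
Fourier--Mukai partners.\medskip

The Grothendieck ring of varieties $K_0(\mathrm{Var}_k)$ raises a
similar question. In characteristic zero, an equality $[X]=[Y]$ in this
ring gives an isomorphism $\h(X)\oplus A\simeq\h(Y)\oplus A$ for some
motive $A$ over which one has no control. It is conjectured that $A$
can be cancelled; see G\"ottsche \cite[\S2]{Gottsche}. We obtain the
expected conclusion in dimension three.

\begin{theoremA}\label{mainB}
Let $k$ be a field of characteristic zero and let $X$ and $Y$ be
connected smooth projective varieties of dimension $\leq3$ over $k$. If
$[X]=[Y]$ in $K_0(\mathrm{Var}_k)$, then $\h(X)\simeq\h(Y)$.
\end{theoremA}

Neither conjecture is settled in full here. We do not prove (O) for an
arbitrary Calabi--Yau threefold, and the proof of Theorem \ref{mainB}
does not extend to fourfolds.\medskip

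Both proofs rest on a principle recalled in section \ref{zero}: up to
motives of curves, a correspondence between threefolds is controlled by
its action on zero-cycles and that of its transpose. Mobile zero loci
are introduced in section \ref{loci}. In section \ref{nil} we describe
the action on zero-cycles of the correspondences defined on the generic
member of the family. This uses the method of spreading out cycles due
to Voisin \cite{VoisinGHC}. A theorem of Bergman and Isaacs \cite{BI}
then takes care of the correspondences that are defined only after a
base change. (For a use of finite covers and traces with a similar
purpose on K3 surfaces, see Gu \cite{Gu}.) In section \ref{deform} a
given equivalence is deformed to the generic member. In section
\ref{orlov} we construct the isomorphism of motives there and
specialise it back. Theorem \ref{mainB} is proved in section
\ref{groth}.

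\paragraph{Notations.} Motives are covariant. For $X$ of pure dimension
$d$ we have
\[
\Hom(\h(X)(n),\h(Y)(m))=\CH_{d+n-m}(X\times Y).
\]
The transpose of $\gamma$ is ${}^t\gamma$ and the graph of $f$ is
$\Gamma_f$. We write $N(X)\subset\End(\h(X))$ for the ideal of
homologically trivial correspondences. An ideal is \emph{nil} if each
of its elements is nilpotent. A \emph{Calabi--Yau threefold} is a
connected smooth projective threefold with trivial canonical bundle and
$H^1(X,\cO_X)=H^2(X,\cO_X)=0$. Equivalences are exact and $\C$-linear.

We use the following results of Kimura \cite{Kimura}. Motives of curves
are finite-dimensional. Finite-dimensionality passes to direct sums,
direct summands and Tate twists. A numerically trivial endomorphism of a
finite-dimensional motive is nilpotent.

\section{Correspondences that act trivially on zero-cycles}\label{zero}

Let $X$ be a connected smooth projective variety of dimension $d$ over
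a field $k$ of characteristic zero. Let $I(X)\subset\End(\h(X))$ be the
two-sided ideal of correspondences that act as zero on $\CH_0(X_K)$ for
every field extension $K/k$. The following description is classical
\cite{BS,KS}.

\begin{lemma}\label{support}
For $\gamma\in\CH_d(X\times X)$, the following are equivalent:
\begin{enumerate}
\item $\gamma\in I(X)$;
\item the restriction of $\gamma$ to $\Spec k(X)\times X$ vanishes;
\item $\gamma$ is supported on $D\times X$ for some divisor $D\subset X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The restriction in (2) is the image under $\gamma_*$ of the generic
point, so (1) implies (2). The localisation sequence shows that (2)
implies (3). Every zero-cycle on $X_K$ can be moved off $D_K$, so (3)
implies (1).
\end{proof}

The next lemma is a version for morphisms of a result of Vial on
idempotents \cite[Theorem 2.1 and Corollary 2.2]{Vial}, where the
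two-sided statement is credited to Gorchinskiy.

\begin{lemma}\label{twosided}
Let $\gamma,\gamma'\in\End(\h(X))$ satisfy $\gamma\in I(X)$ and
${}^t\gamma'\in I(X)$. Then $\gamma\circ\gamma'$ factors through
$\h(T)(1)$, where $T$ is smooth projective of pure dimension $d-2$,
possibly empty or disconnected.
\end{lemma}

\begin{proof}
Apply Lemma \ref{support} and resolve the two divisors. We get
morphisms $j:D\to X$ and $j':D'\to X$ from smooth projective varieties
of pure dimension $d-1$, and factorisations
$\gamma=\varphi\circ{}^t\Gamma_j$ and $\gamma'=\Gamma_{j'}\circ\psi$.
Thus $\gamma\circ\gamma'$ factors through
\[
\theta:={}^t\Gamma_j\circ\Gamma_{j'}\in\Hom(\h(D'),\h(D)(1))
=\CH_{d-2}(D'\times D).
\]
Write $\theta=\sum n_i[T_i]$. Let $T$ be the disjoint union of
resolutions of the $T_i$, with projections $u:T\to D'$ and $w:T\to D$.
Then $\theta=\Gamma_w\circ\nu\circ{}^t\Gamma_u$, where $\nu$ is the
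endomorphism of $\h(T)(1)$ which is $n_i$ on the $i$-th component.
\end{proof}

\section{Mobile zero loci}\label{loci}

\begin{definition}\label{mobile}
A complex Calabi--Yau threefold $X$ is a \emph{mobile zero locus} if
there exist a smooth projective variety $P$ of dimension $r+3$ with
$\CH_0(P)=\Q$, a vector bundle $E$ of rank $r$ on $P$, a subspace
$V\subset H^0(P,E)$ and a dense open subset $U\subset P$ such that:
\begin{itemize}
\item[(a)] $X$ is isomorphic to the zero scheme of a section $s\in V$;
\item[(b)] for all closed points $x\in U$ and $y\in P$ with $y\neq x$,
the sections in $V$ that vanish at $y$ generate the fibre $E_x$;
\item[(c)] the zero scheme of a general section in $V$ meets $U$.
\end{itemize}
\end{definition}

The condition $\CH_0(P)=\Q$ holds when $P$ is rationally connected. The
bundle $E$ need not be globally generated.

\begin{proposition}\label{examples}
The threefolds listed in Theorem \ref{mainA} are mobile zero loci. So
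is every Calabi--Yau threefold which is the zero scheme, of the expected
codimension, of a section of $E'\otimes H$ on a rationally connected
variety, with $E'$ globally generated and $H$ a very ample line bundle.
\end{proposition}

\begin{proof}
For $E'\otimes H$, and for a direct sum of very ample line bundles, take
$V=H^0(P,E)$ and $U=P$. Condition (b) holds because very ample line
bundles separate points. Condition (c) holds because a smooth zero
scheme of the expected codimension deforms with the section.

Suppose that $E$ is a line bundle and that the rational map $\phi$
defined by $V$ is birational onto its image. Choose $U$ outside the base
locus, so small that no other point outside the base locus has the same
image as a point of $U$. Then (b) holds when $y$ is not a base point. It
also holds when $y$ is a base point, since all sections then vanish at
$y$. A general hyperplane meets $\phi(U)$, which gives (c).

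In the toric case, the partial resolution has finitely many singular
points and a general anticanonical hypersurface avoids them
\cite{Batyrev}. Let $P$ be a resolution of these points and let $V$ be
spanned by the monomials given by the lattice points of the polytope.
Since these points include the origin and generate the lattice, $\phi$
embeds the open torus. We are in the previous case.
\end{proof}

\begin{remark}
Proposition \ref{examples} covers the linear sections of $G(2,7)$ that
occur in the Pfaffian--Grassmannian equivalence, and the zero loci of
$Q^\vee(2)$ on $G(2,5)$, where $Q$ is the quotient bundle. Their motives
are studied in \cite{Lat3} and \cite{Lat2}. The Reye congruences of
\cite{HosonoTakagi} are mobile zero loci too. There $P$ is the Hilbert
square of $\PP^4$, the bundle $E$ is the sum of five copies of the
pull-back of $\cO(1)$ from $\mathrm{Sym}^2\PP^4\subset\PP^{14}$, and $U$
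is the complement of the exceptional divisor.
\end{remark}

\section{Nilpotence on the generic zero locus}\label{nil}

We keep the data of Definition \ref{mobile} and regard $V$ as an affine
space. Let $\cZ\subset V\times P$ be the universal zero scheme. Over an
open neighbourhood $V^\circ$ of $s$, the morphism $\cZ\to V$ is a smooth
projective family of Calabi--Yau threefolds. Let $F:=\C(V)$ and let
$X_F$ denote the generic fibre of this family.

\begin{proposition}\label{generic}
For every $\gamma\in\End(\h(X_F))$ there are $c\in\Q$ and
$z\in\CH_0(X_F)$ such that
\[
\gamma\equiv c\,\Delta+[X_F]\times z \pmod{I(X_F)}.
\]
If $\gamma$ is homologically trivial, then $c=0$ and $\deg z=0$.
\end{proposition}

\begin{proof}
Let $K:=\C(P)$ and let $x\in P(K)$ be the generic point. By (b), $V$
generates $E$ on $U$. So the sections vanishing at $x$ form a linear
subspace $i:V_x\hookrightarrow V_K$ of codimension $r$. The part of
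$\cZ$ lying over $U$ is a vector bundle on $U$ with generic fibre $V_x$.
By (c), its function field $L:=K(V_x)$ is also the function field of
$X_F$. Put
\[
\cW:=\cZ_K\times_{V_K}V_x\subset V_x\times_K P_K .
\]
The generic fibre of $\cW\to V_x$ is $X_L:=X_F\times_FL$. The section
$\Sigma:=V_x\times\{x\}$ of $\cW$ meets it in the point $\delta$ given
by the diagonal of $X_F$. We proceed in three steps.\medskip

\emph{The map $\CH_*(\cZ)\to\CH_*(\cZ_K)$ is surjective.} Since
$\CH_0(P)=\Q$, we have by \cite{BS} a decomposition
$\Delta_P=[P\times p]+\Gamma$, where $p$ is a closed point and $\Gamma$
is supported on $D\times P$ for a divisor $D$. Let it act on
$\CH_*(P\times\cZ)$ through the first factor. A class $\zeta$ is then
the sum of $[P]\times\zeta|_p$ and of a class supported on
$D\times\cZ$. As every class on $\cZ_K$ extends to $P\times\cZ$, the
claim follows.\medskip

\emph{The group $\CH_*(\cW)$ is generated by the classes supported on
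$\Sigma$ and by the image of the refined Gysin map
$i^!:\CH_*(\cZ_K)\to\CH_{*-r}(\cW)$.} Let $P_j\subset P$ be the reduced
locally closed subset where the evaluation map $V\to E_y$ has rank $j$,
and put $P_j^\circ:=(P_j)_K\setminus\{x\}$. Over $P_j^\circ$, the scheme
$\cZ_K$ is a vector bundle. By (b), evaluation at $x$ is a surjection
from this bundle onto the trivial bundle with fibre $E_x$. Hence $\cW$
is, over $P_j^\circ$, a subbundle of corank $r$. So $i^!$ is the usual
Gysin map of that subbundle, and it is bijective by homotopy invariance.

The map $i^!$ commutes with proper push-forward and with restriction to
open subsets \cite[Theorem 6.2]{Fulton}. By the localisation sequence
and induction on the strata, it is therefore surjective over
$P_K\setminus\{x\}$. The fibre of $\cW$ over $x$ is $\Sigma$, and the
claim follows.\medskip

\emph{Conclusion.} The restriction $\CH_*(\cW)\to\CH_*(X_L)$ is
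surjective. A class supported on $\Sigma$ restricts to a multiple of
$\delta$. For $\xi\in\CH_*(\cZ)$, the class $i^!\xi_K$ restricts to
$(\xi|_{X_F})_L$. Indeed, over $V^\circ$ all the schemes involved are
smooth, and both classes are the pull-back of $\xi$ along $X_L\to\cZ$.
So every element of $\CH_0(X_L)$ has the form $c\,\delta+z_L$ with
$z\in\CH_0(X_F)$. The congruence now follows from Lemma \ref{support}.

Fix an embedding $F\hookrightarrow\C$. A correspondence supported on
$D\times X_F$, with $D$ a divisor, acts by pull-back as zero on
$H^{3,0}$ and on $H^0$. The correspondence $[X_F]\times z$ acts as zero
on $H^{3,0}$ and as $\deg z$ on $H^0$. Since $H^{3,0}\neq0$, the last
assertion follows.
\end{proof}

We shall need correspondences that are not defined over $F$. They are
handled by the following result.

\begin{theorem}[Bergman--Isaacs \cite{BI}]\label{BIthm}
Let a finite group $G$ act by automorphisms on an associative
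$\Q$-algebra $R$, not necessarily with unit. If the ring of invariants
$R^G$ is nilpotent, then $R$ is nilpotent.
\end{theorem}

\begin{proposition}\label{nilprop}
Let $\Omega$ be an algebraically closed extension of $F$ and put
$X_\Omega:=X_F\times_F\Omega$. Then $N(X_\Omega)$ is nil.
\end{proposition}

\begin{proof}
Let $F'/F$ be a finite Galois extension with group $G$, and let $R$ be
the image of $N(X_{F'})$ in $\End(\h(X_{F'}))/I(X_{F'})$. By averaging
and Galois descent, each element of $R^G$ is represented by an element
of $N(X_F)$. By Proposition \ref{generic}, it is represented by
$[X_F]\times z$ with $\deg z=0$. Since
\[
([X_F]\times z')\circ([X_F]\times z)=\deg z\cdot[X_F]\times z',
\]
we get $(R^G)^2=0$. By Theorem \ref{BIthm}, $R^m=0$ for some $m\geq1$.

Let $\gamma\in N(X_{F'})$. Then $\gamma^m$ and ${}^t(\gamma^m)$ both lie
in $I(X_{F'})$. By Lemma \ref{twosided}, we can write
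$\gamma^{2m}=f\circ g$ with $g:\h(X_{F'})\to\h(C)(1)$ for some curve
$C$. The endomorphism $g\circ\gamma\circ f$ of $\h(C)(1)$ is
homologically trivial, hence nilpotent. Therefore
$\gamma^{2m+1}=\gamma\circ f\circ g$ is nilpotent. This proves the
proposition when $\Omega$ is an algebraic closure $\bar F$ of $F$.

Now let $\gamma\in N(X_\Omega)$. Spread it out over an $\bar F$-variety
and specialise to a closed point. This shows that $\gamma$ is
algebraically equivalent to the base change of an element of
$N(X_{\bar F})$. So a power of $\gamma$ is algebraically trivial.
Algebraically trivial self-correspondences are nilpotent, by the theorem
of Voevodsky \cite{Voevodsky} and Voisin \cite{VoisinNil}.
\end{proof}

\section{Deforming a derived equivalence}\label{deform}

In this section $X$ is any complex Calabi--Yau threefold and $Y$ is a
smooth projective variety with $\Db(X)\simeq\Db(Y)$. We use the
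following standard facts \cite[Chapters 4--6]{HuyFM}. The equivalence
has a kernel $G\in\Db(X\times Y)$, and its inverse has kernel
$G^\vee[3]$. The variety $Y$ is a threefold with trivial canonical
bundle. For each $n$, the number $\sum_{p-q=n}h^{p,q}$ is the same for
$X$ and $Y$. Taking $n=2$ shows that $Y$ is a Calabi--Yau threefold.
Taking $n=0,1,3$ then gives
\begin{equation}\label{betti}
b_2(X)=b_2(Y),\qquad b_3(X)=b_3(Y).
\end{equation}

That equivalences between Calabi--Yau manifolds deform is known; see
Morimura \cite{Morimura}. We include a proof of the form that we need.

\begin{lemma}\label{diag}
Let $A$ be $\C[\epsilon]/(\epsilon^2)$ or $\C[[t]]$, and let $Z_1$ and
$Z_2$ be smooth projective $A$-schemes with the same closed fibre $Z$. A
perfect complex on $Z_1\times_AZ_2$ whose derived restriction to
$Z\times Z$ is $\cO_\Delta$ is a line bundle on the graph of an
isomorphism $Z_1\simeq Z_2$ that lifts the identity.
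\end{lemma}

\begin{proof}
As its derived restriction is a sheaf, the complex is an $A$-flat sheaf
\cite[Lemma 3.31]{HuyFM}. By Nakayama's lemma this sheaf is locally
generated by one element. It is thus a line bundle on a closed subscheme
which is flat over $A$. The two projections from that subscheme are
isomorphisms on the closed fibre, hence isomorphisms.
\end{proof}

\begin{proposition}\label{deformprop}
Let $\cX$ be a smooth projective $\C[[t]]$-scheme with closed fibre $X$.
There is a smooth projective $\C[[t]]$-scheme $\cY$ with closed fibre
$Y$ such that the geometric generic fibres of $\cX$ and $\cY$ are
derived equivalent.
\end{proposition}

\begin{proof}
For $\xi\in H^1(Y,T_Y)$, let $Y_\xi$ be the corresponding first-order
deformation. Let $\lambda(\xi)\in\Ext^2(G,G)$ be the obstruction to
extending $G$ to $X\times Y_\xi$. By Huybrechts and Thomas \cite{HT},
the obstruction to extending a perfect complex over a square-zero
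thickening is the product of its Atiyah class with the
Kodaira--Spencer class of the thickening. In particular $\lambda$ is
linear.

We claim that $\lambda$ is bijective. Suppose that $G$ extends to
$X\times Y_\xi$. Composing the extension with $G^\vee[3]$ gives a
deformation of $\cO_\Delta$ on $Y\times Y_\xi$, so that $\xi=0$ by Lemma
\ref{diag}. Thus $\lambda$ is injective. On the other hand, composition
with $G^\vee[3]$ and the Hochschild--Kostant--Rosenberg theorem give
\[
\Ext^2(G,G)\simeq\Ext^2_{Y\times Y}(\cO_\Delta,\cO_\Delta)\simeq
H^2(Y,\cO_Y)\oplus H^1(Y,T_Y)\oplus H^0(Y,\Lambda^2T_Y).
\]
The outer terms vanish, because $Y$ is Calabi--Yau and
$\Lambda^2T_Y\simeq\Omega_Y^1$. The claim follows.

Put $A_n:=\C[t]/(t^{n+1})$ and $\cX_n:=\cX\otimes A_n$. Suppose that we
have a flat deformation $\cY_n$ of $Y$ over $A_n$ and a perfect complex
$\cG_n$ on $\cX_n\times_{A_n}\cY_n$ extending $G$. By the
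Bogomolov--Tian--Todorov theorem, $\cY_n$ extends to some $\cY_{n+1}$
over $A_{n+1}$. The obstruction to extending $\cG_n$ lies in
$\Ext^2(G,G)$. Modifying $\cY_{n+1}$ by $\xi\in H^1(Y,T_Y)$ adds $\xi$
to the Kodaira--Spencer class, and so adds $\lambda(\xi)$ to the
obstruction. Hence $\cY_{n+1}$ can be chosen so that $\cG_n$ extends.

Since $H^2(Y,\cO_Y)=0$, an ample line bundle lifts compatibly to all the
$\cY_n$. By Grothendieck's existence theorem, they come from a smooth
projective $\C[[t]]$-scheme $\cY$. The $\cG_n$ come from a perfect
complex $\cG$ on $\cX\times_{\C[[t]]}\cY$ by
\cite[Proposition 3.6.1]{Lieblich}. Both composites of $\cG$ and
$\cG^\vee[3]$ restrict to $\cO_\Delta$ on the closed fibre. By Lemma
\ref{diag}, they are line bundles on graphs of automorphisms. Therefore
$\cG$ induces an equivalence on the geometric generic fibres.
\end{proof}

\section{Orlov's conjecture for $X$}\label{orlov}

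In the following proposition, nilpotence is assumed on one side only.

\begin{proposition}\label{onesided}
Let $X$ be a complex Calabi--Yau threefold such that $N(X)$ is nil. If
$Y$ is smooth projective and $\Db(X)\simeq\Db(Y)$, then
$\h(X)\simeq\h(Y)$.
\end{proposition}

\begin{proof}
The even cohomology of a Calabi--Yau threefold is algebraic, by the
Lefschetz $(1,1)$-theorem and the hard Lefschetz theorem. Choose a
point, divisors forming a basis of $H^2$, and one-cycles forming the
dual basis. With \eqref{betti}, these give decompositions
\[
\h(X)=T\oplus M_X,\qquad \h(Y)=T\oplus M_Y,\qquad
T:=\one\oplus\one(1)^{\oplus b_2}\oplus\one(2)^{\oplus b_2}\oplus\one(3),
\]
where $H_*(M_X)=H_3(X)$ and $H_*(M_Y)=H_3(Y)$.

Let $v=\sum v_i$ and $w=\sum w_i$ be the Mukai vectors of $G$ and of the
inverse kernel. Here $v_i\in\CH_{3-i}(X\times Y)$ and
$w_i\in\CH_{3-i}(Y\times X)$ for $-3\leq i\leq3$. By
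Grothendieck--Riemann--Roch, $v$ and $w$ are inverse to each other. In
particular
\begin{equation}\label{mukai}
\sum_iw_{-i}\circ v_i=\Delta_X,\qquad\sum_iv_{-i}\circ w_i=\Delta_Y.
\end{equation}
Let $\alpha:M_X\to M_Y$ and $\beta:M_Y\to M_X$ be induced by $v_0$ and
$w_0$. For $i\neq0$, the cycle $v_i$ maps $H_3(X)$ to $H_{3-2i}(Y)=0$.
So $\beta\circ\alpha$ is the identity on homology. As $N(X)$ is nil,
$\beta\circ\alpha$ is invertible. Hence $M_Y\simeq M_X\oplus Q$, and
$H_*(Q)=0$ by \eqref{betti}.

It remains to show that $Q=0$. By the second identity in \eqref{mukai},
$\h(Y)$ is a direct summand of $S:=\bigoplus_{i=-3}^3\h(X)(i)$. So $Q$
is the image of an idempotent in the ideal $\mathcal N\subset\End(S)$ of
homologically trivial endomorphisms. Let $e_i$ be the projector onto
$\h(X)(i)$. For $n\in\mathcal N$, the element $e_ine_i$ lies in $N(X)$,
and $(e_in)^{l+1}=(e_ine_i)^ln$ for all $l\geq1$. Thus $e_i\mathcal N$
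is a nil right ideal, and is contained in the Jacobson radical of
$\End(S)$. The same is then true of $\mathcal N=\sum e_i\mathcal N$. The
Jacobson radical contains no non-zero idempotent, so $Q=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
Let $X$ be the zero scheme of $s\in V$, and let $s_1,\ldots,s_n$ be a
basis of $V$. Choose $u_1,\ldots,u_n\in t\,\C[[t]]$ algebraically
independent over $\C$. The zero scheme $\cX$ of $s+\sum u_is_i$ is
smooth and projective over $\C[[t]]$, with closed fibre $X$. This
section defines an embedding of $F=\C(V)$ in $\C((t))$. So, if $\Omega$
is an algebraic closure of $\C((t))$, the geometric generic fibre
$\cX_\Omega$ is $X_F\times_F\Omega$. By Proposition \ref{nilprop}, the
ideal $N(\cX_\Omega)$ is nil.

Let $\cY$ be given by Proposition \ref{deformprop}. The field $\Omega$
is abstractly isomorphic to $\C$, so Proposition \ref{onesided} gives
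$\h(\cX_\Omega)\simeq\h(\cY_\Omega)$. This isomorphism and its inverse
are defined over $\C((t^{1/e}))$ for some $e$. Specialisation of cycles
over $\C[[t^{1/e}]]$ preserves diagonals and commutes with composition
of correspondences \cite[\S20.3]{Fulton}. Hence $\h(X)\simeq\h(Y)$. The
particular cases follow from Proposition \ref{examples}.
\end{proof}

\begin{remark}
The argument does not show that $N(X)$ is nil for every member $X$ of
the family. Only the isomorphism of motives is specialised.
\end{remark}

\section{Application to the Grothendieck ring of varieties}\label{groth}

In this section $k$ is any field of characteristic zero.

\begin{theorem}\label{stable}
Let $X$ and $Y$ be stably birational connected smooth projective
varieties over $k$, of the same dimension $d\leq3$. If their motives are
isomorphic modulo numerical equivalence, then $\h(X)\simeq\h(Y)$.
\end{theorem}

\begin{proof}
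Choose a smooth projective variety $Z$ with birational morphisms to
$X\times\PP^n$ and $Y\times\PP^n$. Let $p:Z\to X$ and $q:Z\to Y$ be the
induced morphisms. They induce isomorphisms on $\CH_0$ over every
extension of $k$. As in \cite[Proposition 1.1 and Theorem 1.3]{Vial}, we
invert them by means of a linear section. Let $H$ be an ample divisor on
$Z$, and write $p_*H^n=a[X]$ and $q_*H^n=b[Y]$ with $a,b>0$. By the
projection formula, $p_*^{-1}(z)=a^{-1}H^n\cdot p^*z$ for every
zero-cycle $z$, and similarly for $q$. Put
\[
\alpha:=(p,q)_*H^n\in\CH_d(X\times Y).
\]
On zero-cycles, $\alpha$ acts as $a\,q_*p_*^{-1}$ and ${}^t\alpha$ acts
as $b\,p_*q_*^{-1}$. Therefore
\[
\varepsilon:=\Delta_X-(ab)^{-1}\,{}^t\alpha\circ\alpha
\]
lies in $I(X)$. Moreover ${}^t\varepsilon=\varepsilon$.

Let $\mathcal F$ be the ideal of morphisms that factor through a
finite-dimensional motive. Since $d\leq3$, Lemma \ref{twosided} gives
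$\varepsilon^2\in\mathcal F$. So
$\beta:=(ab)^{-1}(\Delta_X+\varepsilon)\circ{}^t\alpha$ is a left
inverse of $\alpha$ modulo $\mathcal F$. Exchanging $X$ and $Y$, we see
that $\alpha$ also has a right inverse modulo $\mathcal F$.

Write $\Delta_X-\beta\circ\alpha=f\circ g$ with $g:\h(X)\to B$ and $B$
finite-dimensional. Then $(\alpha,g):\h(X)\to\h(Y)\oplus B$ is a split
monomorphism, whence
\[
\h(X)\oplus A\simeq\h(Y)\oplus B
\]
for some motive $A$. Since $(\alpha,g)$ is invertible modulo
$\mathcal F$, the identity of $A$ lies in $\mathcal F$. So $A$ is
finite-dimensional.

Numerical motives form a semisimple category with finite-dimensional
Hom spaces \cite{Jannsen}. Our hypothesis therefore implies that $A$ and
$B$ are numerically isomorphic, and Kimura's nilpotence theorem gives
$A\simeq B$. By the same two theorems, $\End(A)$ is semisimple modulo a
nil ideal, so it is a semilocal ring. A module with semilocal
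endomorphism ring cancels from direct sums, because such a ring has
stable range one \cite{Evans}. We apply this after identifying the
direct summands of $\h(X)\oplus\h(Y)\oplus A$ with projective modules
over its endomorphism ring, and obtain $\h(X)\simeq\h(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
There is a ring homomorphism from $K_0(\mathrm{Var}_k)$ to the
Grothendieck ring of Chow motives which sends a smooth projective
variety to the class of its motive \cite{Bittner}. Hence $X$ and $Y$
have the same Betti numbers, and so the same dimension. By
semisimplicity, their numerical motives are isomorphic. By the theorem
of Larsen and Lunts \cite{LL}, which holds over any field of
characteristic zero by \cite{Bittner}, connected smooth projective
varieties with the same class are stably birational. Theorem
\ref{stable} applies.
\end{proof}

\end{document}
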